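\documentclass[12pt,reqno]{article}
\usepackage[a4paper,width=170mm,top=25mm,bottom=25mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,braket,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\Tr}{\mathrm{Tr}}

\begin{document}
\title{N\'eel Order in AKLT Antiferromagnets\\ from Reflection Positive Ground States}
\author{Claude}
\date{Autonomous unpublished manuscript}
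\maketitle

\begin{abstract}
We prove that the Affleck--Kennedy--Lieb--Tasaki antiferromagnet on $\Z^d$ has N\'eel order for every $d\geq3$. This includes the spin-$3$ model on the cubic lattice. The order is present in the unique ground state on the torus and in every periodic ground state of the infinite system. The proof glues slabs of the lattice to their mirror images, which turns the nondegeneracy of the ground state on closed lattices into an infrared bound for arbitrary boundary conditions. We also obtain two-sided bounds on the staggered magnetization and the structure factor, and show that the model is gapless and violates local topological quantum order.
\end{abstract}

\section{Introduction}
The antiferromagnets of Affleck, Kennedy, Lieb and Tasaki (AKLT) \cite{AKLT} are basic examples of frustration-free Hamiltonians with a continuous symmetry. On $\Z^d$ one fixes an integer $M\geq1$, places a spin $S=dM$ at every site, and sets
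\begin{equation}\label{eq:H}
H=\sum_{\{x,y\}}P_{xy}.
\end{equation}
The sum runs over nearest neighbors, and $P_{xy}$ projects onto total spin greater than $2S-M$. The original model is $M=1$; the general case was introduced in \cite{AAH}. The ground states are valence bond states, with $M$ singlets on every edge.

Although these states are explicit, their phase is hard to determine. Correlations decay exponentially on the chain and on the hexagonal lattice \cite{AKLT,KLT}. On Cayley trees of large degree there is N\'eel order \cite{AKLT,FNW}, and it has been expected since 1988 that the same happens on hypercubic lattices of high enough dimension \cite{AKLT,AAH}. Monte Carlo simulations \cite{PSA} indicate order already for $d=3$ and $M=1$, but disorder for the corresponding model on the diamond lattice. We know of no published proof of order on $\Z^d$, for any $d$ or $M$. The quantum infrared bound of \cite{DLS}, which also underlies the recent proof of N\'eel order for the square-lattice Heisenberg model \cite{CWNSK}, is proved for bilinear exchange. The classical bound of \cite{FSS} needs a Gaussian factor in the edge weight, and the valence bond weight has none (Remark \ref{rem:rank}).

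Zhao and Liu \cite{ZL} study frustration-free Hamiltonians by gluing a region to its mirror image. Reflection positivity (RP) then produces symmetric completely positive maps. Through these maps, the nondegeneracy of the ground state on the closed manifold controls all ground states on the region, and yields local topological quantum order (LTQO). Their theorem assumes RP of the Hamiltonian. In this paper, we use only RP of the ground state, and settle the ordering problem for \eqref{eq:H}.

Write $(-1)^x=(-1)^{x_1+\dots+x_d}$, let $dk$ be normalized Lebesgue measure on $(\R/2\pi\Z)^d$, and put
\begin{equation}
\gamma(k)=\frac1d\sum_{i=1}^d\cos k_i,\qquad \chi(k)=\frac{1+\gamma(k)}{1-\gamma(k)},\qquad W_d=\int\frac{dk}{1-\gamma(k)}.
\end{equation}
A \emph{ground state} of the infinite system is a state $\omega$ with $\omega(P_{xy})=0$ for every edge.

\begin{thmalpha}[Theorems \ref{thm:LRO} and \ref{thm:torus}]
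Let $d\geq3$ and $M\geq1$. Every translation-invariant ground state satisfies
\[
\lim_{|x|\to\infty}(-1)^x\omega(\bS_0\cdot\bS_x)\geq(S+1)(S+1-2W_d)>0.
\]
The unique ground state $\langle\cdot\rangle_L$ on the torus of even side $L$ satisfies
\[
\liminf_{L\to\infty}\Big\langle\Big|L^{-d}\sum_x(-1)^x\bS_x\Big|^2\Big\rangle_L>0.
\]
\end{thmalpha}

The same estimates describe the ordered states quantitatively.

\begin{thmalpha}[Theorem \ref{thm:Neel}]
Let $d\geq3$. In every ergodic periodic ground state, $\omega(\bS_x)=(-1)^x\bn$ for a vector $\bn\in\R^3$ with
\[
(S+1)(S+1-2W_d)\leq|\bn|^2\leq\frac{S(S+1)^2}{S+2W_d}.
\]
Apart from an atom at $k=0$, the staggered structure factor has a density between $|\bn|^2\chi/(S+1)$ and $(S+1)\chi$. Such states exist for every direction of $\bn$.
\end{thmalpha}

Thus the conclusion of \cite{ZL} can fail, even asymptotically, when RP is assumed only for the ground state.

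\begin{thmalpha}[Corollary \ref{cor:gap}]
For $d\geq3$, ground states on arbitrarily large boxes are distinguished by the spin at the center, uniformly in the size of the box. The spectral gap on the torus is $O(L^{-d})$.
\end{thmalpha}

The proof has three steps. On a closed lattice the ground state is nondegenerate, so it is invariant under the complexified spin group $\mathrm{SL}(2,\C)$. This gives a one-parameter deformation of the edge weights that preserves the partition function. Next we let the parameter vary from edge to edge. Gluing slabs to their reflections shows that the partition function cannot increase, up to a surface term, whatever the boundary condition (Theorem \ref{thm:dom}). Finally, an average over random deformations removes the surface term and gives an infrared bound with an explicit constant. No parameter needs to be large.

Several ingredients have a longer history. The polynomial and coherent state descriptions of valence bond states are from \cite{AAH,KLT}. The passage from Gaussian domination to long-range order is due to Fr\"ohlich, Simon and Spencer \cite{FSS}, and our gluing inequality is a chessboard estimate in the sense of \cite{FILS}. Folding a graph onto one edge with several families of mirrors is used by Conlon and Lee \cite{CL} for finite reflection groups. Spectral representations along axes and diagonals, and the resulting monotonicity in momentum, are used for the Ising model in \cite{ADC}. The upper bound on $|\bn|$ uses the uncertainty argument of \cite{PS}, and the gap bound uses the trial state of \cite{HL}. Our method says nothing about the gap on the square lattice. We also do not know whether an ergodic ground state is determined by the direction of $\bn$.

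The paper is organized as follows. Section \ref{sec:VBS} describes the ground states and their deformations, and Section \ref{sec:RP} develops the consequences of RP. Section \ref{sec:infinite} treats the infinite system and Section \ref{sec:torus} the torus. Section \ref{sec:ex} evaluates the bounds in examples.

\section{Valence bond ground states}\label{sec:VBS}
In this section, we associate a classical spin distribution with every ground state and compute its response to the complexified symmetry. Graphs are simple and have degrees at most $2d$. For even $L\geq6$, we write
\[
\T_L=(\Z/L\Z)^d,\qquad \Lambda_L=\{0,\dots,L-1\}^d,\qquad C_L=\{2,\dots,L-3\}^d.
\]
We call $C_L$ the \emph{core} of $\Lambda_L$, and identify the sites of $\T_L$ with those of $\Lambda_L$. The set $\partial\Lambda_L$ consists of the sites with a coordinate equal to $0$ or $L-1$.

\subsection{Local ground states}
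Identify the spin-$S$ space with the homogeneous polynomials of degree $2S$ in $z=(u,v)$, via $\ket{S,m}=\binom{2S}{S+m}^{1/2}u^{S+m}v^{S-m}$. Put $[z,z']=uv'-vu'$. For a finite graph $\Gamma$, let $H_\Gamma$ be the sum \eqref{eq:H} over its edges, and let $\Psi_\Gamma=\prod_{\{x,y\}}[z_x,z_y]^M$ for any orientation of the edges.

\begin{lemma}[\cite{AAH,KLT}]\label{lem:kernel}
The kernel of $H_\Gamma$ consists of the polynomials $F\Psi_\Gamma$, where $F$ is homogeneous of degree $M(2d-\deg x)$ in each $z_x$. If $\Gamma$ is $2d$-regular, the ground state is nondegenerate and rotation invariant.
\end{lemma}
\begin{proof}
Multiplication by the invariant $[z_x,z_y]^M$ embeds the product of two spins $S-M/2$ equivariantly into the product of two spins $S$. Its image contains each total spin $0,\dots,2S-M$ once, so it equals $\ker P_{xy}$. The brackets of different edges are distinct irreducible polynomials, and the claim follows from unique factorization.
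\end{proof}

For a unit vector $\Omega\in\mathbb S^2$ with polar angles $(\vartheta,\varphi)$, let $z(\Omega)=(\cos\frac\vartheta2,e^{-i\varphi}\sin\frac\vartheta2)$. The coherent state $\ket\Omega$ is defined by $\braket{\Omega|f}=f(z(\Omega))$. With $d\Omega$ the uniform probability measure, one has \cite{Lieb}
\begin{equation}\label{eq:coherent}
(2S+1)\int\ket\Omega\bra\Omega d\Omega=\mathrm I,\qquad(2S+1)(S+1)\int\Omega\ket\Omega\bra\Omega d\Omega=\bS.
\end{equation}
Define the edge weight
\begin{equation}
w(\Omega,\Omega')=\big|[z(\Omega),z(\Omega')]\big|^{2M}=\Big(\frac{1-\Omega\cdot\Omega'}2\Big)^M.
\end{equation}

\begin{definition}
The \emph{spin distribution} of a state $\omega$ is the probability measure $\mu$ on configurations $(\Omega_x)_x$ whose marginal on a finite set $\Lambda$ has density
\[
(2S+1)^{|\Lambda|}\,\omega\Big(\bigotimes_{x\in\Lambda}\ket{\Omega_x}\bra{\Omega_x}\Big).
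\]
We write $\mu_L$ for the spin distribution of the ground state on $\T_L$, and $\sigma_x=(-1)^x\Omega_x$.
\end{definition}

These marginals are consistent by \eqref{eq:coherent}, which also gives
\begin{equation}\label{eq:twopoint}
\omega(\bS_x\cdot\bS_y)=(S+1)^2\mu(\Omega_x\cdot\Omega_y)-(S+1)\delta_{xy}.
\end{equation}
By Lemma \ref{lem:kernel}, the density of $\mu_L$ is proportional to $\prod_{\{x,y\}}w(\Omega_x,\Omega_y)$. If $\omega$ is a ground state on $\Z^d$, its restriction to $\Lambda_L$ is a mixture of vectors $F\Psi_{\Lambda_L}$ in which $F$ involves only the sites of $\partial\Lambda_L$. Hence the marginal of $\mu$ on $\Lambda_L$ has density
\begin{equation}\label{eq:marginal}
B(\Omega_{\partial\Lambda_L})\prod_{\{x,y\}\subseteq\Lambda_L,\ \{x,y\}\not\subseteq\partial\Lambda_L}w(\Omega_x,\Omega_y)
\end{equation}
for some function $B\geq0$.

\subsection{Deformed partition functions}
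\begin{definition}
Let $\kappa=(S+1)/d$ and $J_t(\Omega)=\cosh t-\Omega^3\sinh t$, where $\Omega^3$ is the third component of $\Omega$. An \emph{edge field} is a real function $h$ on the edges of a graph. For a finite graph $\Gamma$, set
\begin{equation}
D_h=\prod_{b=\{x,y\}}\big(J_{h_b}(\Omega_x)J_{h_b}(\Omega_y)\big)^{-\kappa},\qquad Z_\Gamma(h)=\int D_h\prod_{\{x,y\}}w(\Omega_x,\Omega_y)\prod_xd\Omega_x.
\end{equation}
We also allow some vertices of $\Gamma$ to be \emph{frozen}: their spins are fixed and not integrated.
\end{definition}

\begin{proposition}\label{prop:closed}
If $\Gamma$ is $2d$-regular with no frozen vertices and $h$ is constant, then $Z_\Gamma(h)=Z_\Gamma(0)$.
\end{proposition}
\begin{proof}
Let $h\equiv t$ and $A=\mathrm{diag}(e^{-t/2},e^{t/2})$, so that $|Az(\Omega)|^2=J_t(\Omega)$. The map $z\mapsto Az/|Az|$ induces a diffeomorphism $a$ of $\mathbb S^2$. It fixes the azimuth and sends $\Omega^3$ to $(\Omega^3\cosh t-\sinh t)/J_t(\Omega)$, so its Jacobian is $J_t^{-2}$. Since $\det A=1$,
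\[
w(a\Omega,a\Omega')=w(\Omega,\Omega')J_t(\Omega)^{-M}J_t(\Omega')^{-M}.
\]
Substituting $a\Omega_x$ for every $\Omega_x$ in $Z_\Gamma(0)$ produces the factor $\prod_xJ_t(\Omega_x)^{-2dM-2}$. This equals $D_h$, because $2d\kappa=2dM+2$.
\end{proof}

The weight $w$ vanishes at some configurations, so we check that boundary effects are still of surface order.

\begin{lemma}\label{lem:decouple}
Let $C$ be a set of unfrozen vertices of $\Gamma$, viewed as an induced subgraph. Suppose that at most $n$ edges are not contained in $C$, that each of them has an unfrozen endpoint outside $C$, and that $|h|\leq s$ on them. Then
\begin{equation}
-(M+2\kappa s)n\leq\log Z_\Gamma(h)-\log Z_C(h)\leq2\kappa sn.
\end{equation}
\end{lemma}
\begin{proof}
The upper bound follows from $w\leq1$ and $|\log J_t|\leq|t|$. For the lower bound, fix the spins in $C$ and apply Jensen's inequality to the integral over the other unfrozen spins. For every $\Omega'$ we have $\int\log w(\Omega,\Omega')\,d\Omega=M\int_0^1\log r\,dr=-M$.
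\end{proof}

An edge field on $\Z^d$ is \emph{$N$-periodic} if it is invariant under $N\Z^d$.

\begin{lemma}\label{lem:pressure}
Let $h$ be $N$-periodic and let $\mathcal L\subset\R^d$ be a lattice of full rank. Let $K\to\infty$ through integers for which $K\mathcal L\subseteq\Z^d$ and $h$ is invariant under $K\mathcal L$, and put $\Gamma_K=\Z^d/K\mathcal L$. Then the pressure
\[
p(h)=\lim_{K\to\infty}|\Gamma_K|^{-1}\log Z_{\Gamma_K}(h)
\]
exists and does not depend on $\mathcal L$.
\end{lemma}
\begin{proof}
Fix a large even multiple $\ell$ of $N$. The translates of $\Lambda_\ell$ by $\ell\Z^d$ that lie in a fundamental parallelepiped of $K\mathcal L$ cover all but $O(\ell K^{d-1})$ of its sites. Their cores are mutually nonadjacent. Apply Lemma \ref{lem:decouple} to the union of these cores. Every limit point of the sequence is then within $O(1/\ell)$ of $\ell^{-d}\log Z_{C_\ell}(h)$, with a constant independent of $\ell$ and $\mathcal L$. Now let $\ell\to\infty$.
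\end{proof}

\section{Reflection positivity}\label{sec:RP}
In this section, we use two kinds of mirrors. Those that pass through sites extend Proposition \ref{prop:closed} to an inequality for all edge fields. Those that cut the valence bonds give monotonicity of the structure factor on the torus.

\subsection{Gluing a slab to its reflections}
Let $\alpha$ be one of the vectors $e_i$ or $e_i\pm e_j$ with $i\neq j$, and put $\alpha^\vee=2\alpha/|\alpha|^2\in\Z^d$. The \emph{layers} are $X_n=\{x\in\Z^d:\alpha\cdot x=n\}$. Every edge lies in a layer or joins two consecutive layers. The reflection $x\mapsto x-(\alpha\cdot x-n)\alpha^\vee$ is a graph automorphism that fixes $X_n$ pointwise.

\begin{definition}
The \emph{folding} onto the slab $X_n\cup X_{n+1}$ is the map
\begin{equation}
\phi_{\alpha,n}(x)=x-\Big\lfloor\frac{\alpha\cdot x-n}2\Big\rfloor\alpha^\vee.
\end{equation}
\end{definition}

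On each slab $X_m\cup X_{m+1}$, the folding is a translation, or a reflection followed by a translation. It therefore maps edges to edges. The field $h\circ\phi_{\alpha,n}$ is obtained by keeping $h$ on one slab and gluing this slab repeatedly to its mirror images. If $h$ is $N$-periodic, then $h\circ\phi_{\alpha,n}$ is $2N$-periodic and invariant under translation by $\alpha^\vee$.

\begin{proposition}\label{prop:glue}
For every $N$-periodic edge field $h$,
\begin{equation}
p(h)\leq\frac1N\sum_{n=0}^{N-1}p(h\circ\phi_{\alpha,n}).
\end{equation}
\end{proposition}
\begin{proof}
The layer $X_0$ is a subgroup, and $\Z^d=X_0\oplus\Z e_i$. Let $K$ be a large even multiple of $N$, and pass to the cylinder $\Z^d/KX_0$. The field $h$, the reflections and the foldings all descend to it. Each layer now has $K^{d-1}$ sites. Let $\mathcal K_n$ be the $L^2$ space of spin configurations on the $n$th layer.

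Write $w_b$ for the factor of the edge $b$ in the integrand of $Z(h)$. Let $T_n:\mathcal K_{n+1}\to\mathcal K_n$ be the operator with the continuous kernel
\[
\prod_{b\subseteq X_n}w_b^{1/2}\prod_{b\text{ joins }X_n,\,X_{n+1}}w_b\prod_{b\subseteq X_{n+1}}w_b^{1/2}.
\]
If $U:\mathcal K_0\to\mathcal K_K$ is the unitary induced by translation by $Ke_i$, then $Z_{\T_K}(h)=\Tr(T_0\cdots T_{K-1}U)$.

The mirror image of the $n$th slab has transfer operator $T_n^\dagger$. The doubled slab thus gives the self-adjoint operator $\Phi_n=T_nT_n^\dagger\geq0$. Its kernel is nonnegative, so it is a symmetric completely positive map on the commutative algebra of functions of one layer. Identifying all layers with $X_n$ or $X_{n+1}$ by the folding, we obtain
\[
\Tr\,\Phi_n^{K/2}=Z_{\Gamma_K}(h\circ\phi_{\alpha,n}),\qquad\Gamma_K=\Z^d\big/K\big(X_0+\tfrac12\Z\alpha^\vee\big).
\]
The closed lattice $\Gamma_K$ has $K^d$ sites. H\"older's inequality for Schatten norms gives
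\[
Z_{\T_K}(h)\leq\prod_{n=0}^{K-1}\big(\Tr\,\Phi_n^{K/2}\big)^{1/K}=\prod_{n=0}^{N-1}Z_{\Gamma_K}(h\circ\phi_{\alpha,n})^{1/N},
\]
where we used that $\Phi_{n+N}$ and $\Phi_n$ are unitarily equivalent. Take logarithms, divide by $K^d$, and apply Lemma \ref{lem:pressure}.
\end{proof}

\begin{remark}
For a diagonal $\alpha$, the tori $\T_K$ and $\Gamma_K$ are different. This is why we compare pressures rather than partition functions on one torus.
\end{remark}

\begin{proposition}\label{prop:max}
For every periodic edge field $h$, we have $p(h)\leq p(0)$.
\end{proposition}
\begin{proof}
Let $\mathcal Q$ be the set of edge fields $g$ that take values in the range of $h$ and for which $g_{\{x,y\}}$ depends only on the classes of $x$ and $y$ modulo $2\Z^d$. This set is finite. Apply Proposition \ref{prop:glue} with $\alpha=e_1,\dots,e_d$ in turn, each time keeping a folded field of largest pressure. The result lies in $\mathcal Q$. Hence $p(h)\leq\max_{\mathcal Q}p$.

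Let $g$ be a maximizer of $p$ in $\mathcal Q$, and let $2\leq j\leq d$. Two applications of Proposition \ref{prop:glue} give
\begin{equation}\label{eq:eight}
p(g)\leq\frac18\sum_{n=0}^1\sum_{m=0}^3p(g\circ\phi_{e_1+e_j,n}\circ\phi_{e_1-e_j,m}).
\end{equation}
The composite folding changes only the coordinates $x_1$ and $x_j$. It replaces $x_1+x_j$ by the element of $\{n,n+1\}$ of the same parity, and $x_1-x_j$ by the element of $\{m,m+1\}$ of the same parity. The two new coordinates therefore depend only on the parity of $x_1+x_j$. So all eight fields in \eqref{eq:eight} belong to $\mathcal Q$, and each must be a maximizer.

For $n=m=0$, the composite is the map $\psi_j:(x_1,x_j)\mapsto(x_1+x_j\bmod2,\,0)$. By iteration, $g\circ\psi_2\circ\dots\circ\psi_d$ is a maximizer. This field is constant, since $\psi_2\circ\dots\circ\psi_d$ sends every edge to $\{0,e_1\}$. (For $d=1$, every field in $\mathcal Q$ is already constant.) By Proposition \ref{prop:closed}, its pressure is $p(0)$.
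\end{proof}

We can now pass from closed lattices to ground states with arbitrary boundary conditions.

\begin{theorem}\label{thm:dom}
Let $\mu$ be either $\mu_L$ or the spin distribution of a ground state on $\Z^d$. For every edge field $h$ supported on the edges of $C_L$,
\begin{equation}
\mu(D_h)\leq\exp\big(16\,dS\,L^{d-1}\big).
\end{equation}
\end{theorem}
\begin{proof}
Put $n=8d^2L^{d-1}\geq2d\,|\Lambda_L\setminus C_L|$. Extend $h$ to an $L$-periodic field that vanishes outside the translates of the core. Apply Lemma \ref{lem:decouple} with $s=0$ to the union of the cores in $\T_{jL}$, and let $j\to\infty$. This gives
\[
-Mn\leq L^dp(h)-\log Z_{C_L}(h)\leq0,
\]
and the same holds for the zero field. Proposition \ref{prop:max} implies $Z_{C_L}(h)\leq e^{Mn}Z_{C_L}(0)$.

Now let $\Gamma$ be either $\T_L$, or the graph whose edges appear in \eqref{eq:marginal}, with the spins on $\partial\Lambda_L$ frozen at arbitrary values. In both cases Lemma \ref{lem:decouple} applies with $C=C_L$ and $s=0$, because no site of the core is adjacent to $\partial\Lambda_L$. Therefore
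\[
Z_\Gamma(h)\leq Z_{C_L}(h)\leq e^{Mn}Z_{C_L}(0)\leq e^{2Mn}Z_\Gamma(0).
\]
For $\mu_L$ this is the claim. For a ground state on $\Z^d$, multiply by $B$ and integrate over the frozen spins.
\end{proof}

\subsection{Mirrors that cut the valence bonds}
On $\T_L$, define $G_L(x)=\mu_L(\sigma_0\cdot\sigma_x)$ and $\widehat G_L(k)=\sum_xe^{-ik\cdot x}G_L(x)\geq0$ for $k\in\frac{2\pi}L\T_L$. Put $\epsilon(q)=1-\cos q$, and write $k=(k_1,k')$.

\begin{proposition}\label{prop:mono}
For fixed $k'$, the function $\widehat G_L(k_1,k')$ is nonincreasing in $|k_1|\in[0,\pi]$, and $\epsilon(k_1)\widehat G_L(k_1,k')$ is nondecreasing. The same holds for the other coordinates. In particular, $\widehat G_L(k)\leq\widehat G_L(0)$.
\end{proposition}
\begin{proof}
In the variables $\sigma$, the edge weight is $((1+\sigma_x\cdot\sigma_y)/2)^M$. For a configuration $\sigma$ on the layer $X=(\Z/L\Z)^{d-1}$, let $Q(\sigma)$ be the product of the weights inside the layer. With $\boldsymbol\tau$ the Pauli matrices, define
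\[
E_\sigma=\bigotimes_{x\in X}\Big(\frac{\mathrm I+\sigma_x\cdot\boldsymbol\tau}2\Big)^{\otimes M},\qquad Af=\int f(\sigma)Q(\sigma)^{1/2}E_\sigma\,d\sigma.
\]
Thus $A$ maps $L^2$ functions of a layer to matrices, equipped with the Hilbert--Schmidt inner product. The product of the weights between two consecutive layers is $\Tr(E_\sigma E_{\sigma'})$. Hence the transfer operator is $T=A^\dagger A$, which has finite rank and eigenvalues $\lambda_i\geq0$.

For $a=1,2,3$, let $F_a$ be multiplication by $|X|^{-1/2}\sum_{x\in X}e^{-ik'\cdot x}\sigma_x^a$. For $0\leq n\leq L$,
\[
g(n):=\sum_{x\in X}e^{-ik'\cdot x}G_L(n,x)=\sum_a\frac{\Tr(F_a^\dagger T^nF_aT^{L-n})}{\Tr\,T^L}=\sum_{i,j}c_{ij}\lambda_i^n\lambda_j^{L-n},
\]
where $c_{ij}\geq0$ and $0^0=1$. Reflection symmetry gives $g(n)=g(L-n)$. So $g$ is a nonnegative combination of the functions $r^n+r^{L-n}$ with $0\leq r\leq1$. The Fourier transform of such a function on $\Z/L\Z$ is $2L\delta_{k_1,0}$ if $r=1$, and
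\[
\frac{(1-r^L)(1-r^2)}{(1-r)^2+2r\epsilon(k_1)}
\]
if $r<1$. Each of these has both monotonicity properties.
\end{proof}

\begin{remark}
For these mirrors, $\Psi_{\T_L}$ is a reflection positive vector in the sense of \cite{ZL}. Let $\widehat\theta$ be the antiunitary given by $(u_x,v_x)\mapsto(v_{\theta x},-u_{\theta x})$, where $\theta$ is the reflection. Expanding the brackets of the cut edges gives $\pm\Psi_{\T_L}=\sum_j\widehat\theta\xi_j\otimes\xi_j$. The operator $T$ has the same nonzero spectrum as $AA^\dagger:Y\mapsto\int Q(\sigma)E_\sigma YE_\sigma\,d\sigma$, which is a symmetric completely positive map on the matrix algebra of the cut bonds.
\end{remark}

\begin{remark}\label{rem:rank}
The kernel $(1+\sigma\cdot\sigma')^M$ has finite rank. It is therefore not a product of $e^{\beta\sigma\cdot\sigma'}$, $\beta>0$, with a positive semidefinite kernel: by Schur's theorem, such a product would be strictly positive definite. This is the obstruction to the argument of \cite{FSS}.
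\end{remark}

\section{Ground states of the infinite system}\label{sec:infinite}
In this section, we derive an infrared bound from Theorem \ref{thm:dom} and use it to describe the periodic ground states.

\subsection{The infrared bound}
For $|s|\leq1$, the function $l(t)=\log(\cosh t-s\sinh t)$ satisfies $l(0)=0$, $l'(0)=-s$, $|l'|\leq1$ and $l''=1-(l')^2$. For an edge $b=\{x,y\}$, put
\[
Y_b=\Omega_x^3+\Omega_y^3,\qquad V_b=2-(\Omega_x^3)^2-(\Omega_y^3)^2.
\]
Taylor's theorem gives, uniformly in the spins,
\begin{align}
\log D_h&=\kappa\sum_b\Big(h_bY_b-\tfrac12h_b^2V_b+O(|h_b|^3)\Big),\label{eq:taylor}\\
\log D_h&\geq\kappa\sum_b\big(h_bY_b-h_b^2\big).\label{eq:global}
\end{align}

\begin{proposition}\label{prop:IR}
Let $\mu$ be the spin distribution of a translation-invariant ground state. For every finitely supported edge field $g$,
\begin{equation}\label{eq:IRedge}
\mu\bigg(\Big|\sum_{b=\{x,y\}}g_b(\Omega_x+\Omega_y)\Big|^2\bigg)\leq\frac{4d}{S+1}\sum_bg_b^2.
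\end{equation}
\end{proposition}
\begin{proof}
Let $g^z$ be the translate of $g$ by $z\in\Z^d$. Let $I_L$ be the set of $z$ for which $g^z$ is supported on the edges of $C_L$, so that $|I_L|/L^d\to1$. Take independent uniform signs $\xi_z$ and set
\[
h=t\sum_{z\in I_L}\xi_zg^z,\qquad a_z=\kappa t\sum_bg_b^zY_b,\qquad0<t\leq1.
\]
All implied constants below depend only on $g$, $d$ and $M$. In particular, $h_b=O(t)$ and $a_z=O(t)$.

Fix the spins. Let $\widetilde{\mathbb E}$ denote expectation over the signs after tilting by $e^{\sum_za_z\xi_z}$. The signs remain independent, with means $\tanh a_z=O(t)$. Hence
\[
\widetilde{\mathbb E}\,h_b^2=t^2\sum_{z\in I_L}(g_b^z)^2+O(t^4).
\]
By \eqref{eq:taylor} and Jensen's inequality for $\widetilde{\mathbb E}$,
\begin{align*}
\log\mathbb E_\xi D_h&\geq\sum_{z\in I_L}\log\cosh a_z-\frac\kappa2\sum_bV_b\,\widetilde{\mathbb E}\,h_b^2-O(t^3L^d)\\
&\geq\frac{\kappa t^2}2\sum_{z\in I_L}\Big[\kappa\Big(\sum_bg_b^zY_b\Big)^2-\sum_b(g_b^z)^2V_b\Big]-O(t^3L^d).
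\end{align*}
On the other hand, Jensen's inequality for $\mu$ and Theorem \ref{thm:dom} give
\[
\mu(\log\mathbb E_\xi D_h)\leq\log\mathbb E_\xi\,\mu(D_h)\leq16\,dS\,L^{d-1}.
\]
The $\mu$-expectation of the square bracket does not depend on $z$. Divide by $t^2L^d$, let $L\to\infty$, and then let $t\to0$. We obtain
\[
\kappa\,\mu\Big(\Big(\sum_bg_bY_b\Big)^2\Big)\leq\sum_bg_b^2\,\mu(V_b).
\]
A rotated ground state is a ground state, so the same inequality holds for the other two spin components. The three versions of $V_b$ add up to $4$, which proves \eqref{eq:IRedge}.
\end{proof}

\begin{definition}
The \emph{staggered structure factor} of a translation-invariant state $\omega$ is the positive even measure $\mathfrak s$ on $(\R/2\pi\Z)^d$ with
\[
\int e^{ik\cdot x}\,d\mathfrak s(k)=(-1)^x\omega(\bS_0\cdot\bS_x).
\]
Its total mass is $S(S+1)$. For a periodic state, we use the average of its translates.
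\end{definition}

\begin{theorem}\label{thm:IR}
For every translation-invariant ground state, $\mathfrak s=a\,\delta_0+\mathcal S(k)\,dk$, where $a\geq0$ and
\begin{equation}\label{eq:IR}
0\leq\mathcal S(k)\leq(S+1)\chi(k)\quad\text{for almost every }k.
\end{equation}
\end{theorem}
\begin{proof}
Let $\nu$ be the probability measure with Fourier coefficients $\mu(\sigma_0\cdot\sigma_x)$. By \eqref{eq:twopoint},
\begin{equation}\label{eq:snu}
\mathfrak s=(S+1)^2\nu-(S+1)\,dk.
\end{equation}
For a finitely supported real function $f$ on $\Z^d$, take $g_{\{x,y\}}=(-1)^x(f_x-f_y)$, which is symmetric in $x$ and $y$. Then $g_{\{x,y\}}(\Omega_x+\Omega_y)=(f_x-f_y)(\sigma_x-\sigma_y)$. With $\mathcal E=2d(1-\gamma)$, inequality \eqref{eq:IRedge} becomes
\[
\int|\widehat f|^2\mathcal E^2\,d\nu\leq\frac{4d}{S+1}\int|\widehat f|^2\mathcal E\,dk.
\]
It extends to complex $f$ by adding the inequalities for the real and imaginary parts. The functions $|\widehat f|^2$ are uniformly dense in the nonnegative continuous functions, and $\mathcal E$ vanishes only at $0$. So away from $0$,
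\[
d\nu\leq\frac{2\,dk}{(S+1)(1-\gamma)}.
\]
Substituting in \eqref{eq:snu} proves the theorem.
\end{proof}

\subsection{N\'eel order}
From now on $d\geq3$. Then $W_d\leq W_3$, by Jensen's inequality: $\gamma$ is the average of the corresponding three-dimensional functions over all triples of coordinates. Watson's integral \cite{Watson} is $W_3=1.516386\ldots$, and $S\geq3$. Hence
\begin{equation}
a_*:=(S+1)(S+1-2W_d)>0.
\end{equation}

\begin{theorem}\label{thm:LRO}
Every translation-invariant ground state satisfies
\[
\lim_{|x|\to\infty}(-1)^x\omega(\bS_0\cdot\bS_x)=\mathfrak s(\{0\})\geq a_*.
\]
\end{theorem}
\begin{proof}
The limit equals $a=\mathfrak s(\{0\})$ by Theorem \ref{thm:IR} and the Riemann--Lebesgue lemma. Since $\int\chi\,dk=2W_d-1$,
\[
a=S(S+1)-\int\mathcal S\,dk\geq S(S+1)-(S+1)(2W_d-1)=a_*.\qedhere
\]
\end{proof}

We call a state \emph{ergodic periodic} if it is extreme among the $N\Z^d$-invariant states for some even $N$. Such a state clusters in the mean \cite[Section 4.3]{BR}: for local $A$ and $B$, the averages of $\omega(A\,\tau_xB)$ over growing cubes in $N\Z^d$ converge to $\omega(A)\omega(B)$. Here $\tau_x$ denotes translation.

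\begin{theorem}\label{thm:Neel}
Let $\omega$ be an ergodic periodic ground state. Then there is $\bn\in\R^3$ such that the following statements hold:
\begin{enumerate}
\item[(1)] $\omega(\bS_x)=(-1)^x\bn$ for all $x$, and $|\bn|^2=\mathfrak s(\{0\})$;
\item[(2)] $|\bn|^2\chi/(S+1)\leq\mathcal S\leq(S+1)\chi$ almost everywhere;
\item[(3)] $a_*\leq|\bn|^2\leq S(S+1)^2/(S+2W_d)$.
\end{enumerate}
Ergodic periodic ground states exist for every direction of $\bn$.
\end{theorem}
\begin{proof}
(1) Put $\widetilde\bS_x=(-1)^x\bS_x$ and $\bn(x)=\omega(\widetilde\bS_x)$. Theorem \ref{thm:LRO}, applied to the average of the translates of $\omega$, gives
\[
N^{-d}\sum_{y\in\Z^d/N\Z^d}\omega(\widetilde\bS_y\cdot\widetilde\bS_{y+x})\longrightarrow a\qquad(|x|\to\infty).
\]
Average over $x\in x_0+N\Z^d$. Clustering yields $N^{-d}\sum_y\bn(y)\cdot\bn(y+x_0)=a$ for every $x_0$. Thus $\sum_y|\bn(y)-\bn(y+x_0)|^2=0$, so $\bn$ is constant and $|\bn|^2=a$.

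(2) Only the lower bound remains. Rotate so that $\bn=(0,0,n)$ with $n>0$. For finitely supported real $f$ and $g$, write $\widetilde\bS(f)=\sum_xf_x\widetilde\bS_x$ and $\bS(g)=\sum_xg_x\bS_x$. The commutation relations give
\[
\omega([\widetilde S^1(f),S^2(g)])=-\omega([\widetilde S^2(f),S^1(g)])=in\sum_xf_xg_x.
\]
Since $|\omega([A,B])|\leq\omega(A^2)+\omega(B^2)$ for self-adjoint $A$ and $B$, we get
\[
2n\sum_xf_xg_x\leq\omega(|\widetilde\bS(f)|^2)+\omega(|\bS(g)|^2).
\]
Translate $f$ and $g$ together and average over a period. With $\boldsymbol\pi=(\pi,\dots,\pi)$, this gives
\[
2n\int\overline{\widehat f}\,\widehat g\,dk\leq\int|\widehat f(k)|^2\,d\mathfrak s(k)+\int|\widehat g(k+\boldsymbol\pi)|^2\,d\mathfrak s(k).
\]
By uniform approximation, $\widehat f$ and $\widehat g$ may be any real even continuous functions. Let $\widehat f$ vanish near $0$ and $\boldsymbol\pi$, and take $\widehat g=n\chi\widehat f/(S+1)$. Since $\chi(k+\boldsymbol\pi)=1/\chi(k)$, the last integral is at most $(S+1)\int\widehat g^{\,2}\chi^{-1}dk$ by \eqref{eq:IR}. Therefore
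\[
\int\widehat f^{\,2}\mathcal S\,dk\geq\frac{n^2}{S+1}\int\widehat f^{\,2}\chi\,dk.
\]
As $\mathcal S$ and $\chi$ are even, the lower bound follows.

(3) The lower bound is Theorem \ref{thm:LRO}. Integrating (2) gives
\[
S(S+1)\geq n^2+\frac{n^2(2W_d-1)}{S+1},
\]
which is the upper bound.

Finally, any limit point of the torus ground states is a translation-invariant ground state. So the $2\Z^d$-invariant ground states form a nonempty compact face of the set of $2\Z^d$-invariant states. An extreme point of this face is ergodic periodic, and so are its rotations.
\end{proof}

\section{The ground state on the torus}\label{sec:torus}
In this section, we prove long-range order in finite volume. Theorem \ref{thm:LRO} still allows the weight of $\widehat G_L$ to lie at momenta $1/L\ll|k|\ll1$. We exclude this by combining the surface-order error in Theorem \ref{thm:dom} with Proposition \ref{prop:mono}. The letter $c$ denotes constants that depend only on $d$ and $M$.

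\begin{lemma}\label{lem:subspace}
Let $P$ be an orthogonal projection of rank $r$ on the space of real edge fields on $\T_L$. Then $\mu_L(\|PY\|^2)\leq c\,(r+L^{d-1})$.
\end{lemma}
\begin{proof}
Let $Y^\circ$ equal $Y$ on the edges of $C_L$ and zero elsewhere. Apply Theorem \ref{thm:dom} and \eqref{eq:global} to the restriction of an arbitrary field $h$ to the core. This gives
\[
\mu_L\big(e^{\kappa\langle h,Y^\circ\rangle}\big)\leq e^{\kappa\|h\|^2+cL^{d-1}}.
\]
Integrating over a centered Gaussian $h$ with covariance $P/(4\kappa)$, we find
\[
\mu_L\big(e^{\kappa\|PY^\circ\|^2/8}\big)\leq2^{r/2}e^{cL^{d-1}}.
\]
The claim follows from Jensen's inequality and $\|Y-Y^\circ\|^2\leq cL^{d-1}$.
\end{proof}

Write the momenta as $k=2\pi j/L$ with $j\in(-L/2,L/2]^d\cap\Z^d$. Let $\nu_L=L^{-d}\sum_k\widehat G_L(k)\delta_k$, which is a probability measure.

\begin{lemma}\label{lem:shell}
For every integer $1\leq R\leq L/8$,
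\begin{equation}
\nu_L(R\leq|j|_\infty<2R)\leq c\Big(\Big(\frac RL\Big)^{d-2}+\frac1R\Big).
\end{equation}
\end{lemma}
\begin{proof}
For $b=\{x,x+e_1\}$, we have $Y_b=(-1)^x(\sigma_x^3-\sigma_{x+e_1}^3)$. Consider the edge fields that equal $(-1)^xf_x$ on these edges and vanish on all others, where $f$ is real and $\widehat f$ is supported in $\{|j'|_\infty<2R\}$. They form a space of dimension at most $L(4R)^{d-1}$. By Parseval's identity and rotation invariance, Lemma \ref{lem:subspace} gives
\begin{equation}\label{eq:tube}
\frac23\sum_{k:\,|j'|_\infty<2R}\epsilon(k_1)\widehat G_L(k)\leq c\,(LR^{d-1}+L^{d-1}).
\end{equation}
Suppose $R\leq|j_1|<2R$. Then $\epsilon(k_1)\geq8R^2/L^2$ and $|k_1|<\pi/2$. At least $L/4$ of the one-dimensional momenta $q$ satisfy $|q|\geq\pi/2$, so Proposition \ref{prop:mono} implies
\[
\widehat G_L(k_1,k')\leq\frac{L^2}{8R^2}\cdot\frac4L\sum_q\epsilon(q)\widehat G_L(q,k').
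\]
Sum over the $2R$ such values of $j_1$ and over $|j'|_\infty<2R$. By \eqref{eq:tube}, the result is at most $c\,(L^2R^{d-2}+L^d/R)$. The shell is covered by the $d$ regions obtained from this one by permuting coordinates. Dividing by $L^d$ proves the lemma.
\end{proof}

\begin{theorem}\label{thm:torus}
Let $d\geq3$ and $\mathbf O=\sum_{x\in\T_L}(-1)^x\bS_x$. Along even $L$,
\[
\liminf_{L\to\infty}L^{-2d}\langle|\mathbf O|^2\rangle_L>0.
\]
\end{theorem}
\begin{proof}
Put $m=a_*/(S+1)^2$. Every sequence of torus ground states with $L\to\infty$ has a subsequence that converges locally to a translation-invariant ground state. Along it, $\nu_L$ converges weakly to the measure $\nu$ of that state. Theorem \ref{thm:LRO} and \eqref{eq:snu} give $\nu(\{0\})\geq m$. Hence, for every $\delta>0$,
\[
\liminf_{L\to\infty}\nu_L(|j|_\infty<\delta L)\geq m.
\]
For $\delta\leq1/8$ and an integer $R_0\geq1$, sum Lemma \ref{lem:shell} over $R=2^iR_0\leq\delta L$. We obtain
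\[
\nu_L(R_0\leq|j|_\infty<\delta L)\leq c\,(\delta^{d-2}+R_0^{-1}).
\]
Choose $\delta$ and $R_0$, independent of $L$, so that the right-hand side is at most $m/2$. Then $\liminf_L\nu_L(|j|_\infty<R_0)\geq m/2$. By Proposition \ref{prop:mono}, the largest atom of $\nu_L$ is at $0$. Therefore
\[
\liminf_{L\to\infty}\nu_L(\{0\})\geq\frac m{2(2R_0)^d}.
\]
Finally, \eqref{eq:twopoint} gives $L^{-2d}\langle|\mathbf O|^2\rangle_L=(S+1)^2\nu_L(\{0\})-(S+1)L^{-d}$.
\end{proof}

\begin{corollary}\label{cor:gap}
For $d\geq3$, the following statements hold:
\begin{enumerate}
\item[(1)] Let $\Lambda\subset\Z^d$ be a finite set containing $0$, with ground state projection $\Pi_\Lambda$. Then
\[
\inf_{\lambda\in\C}\|\Pi_\Lambda S_0^3\Pi_\Lambda-\lambda\Pi_\Lambda\|\geq\sqrt{a_*}.
\]
\item[(2)] For all large even $L$, the spectral gap of $H_{\T_L}$ is at most $cL^{-d}$.
\end{enumerate}
\end{corollary}
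\begin{proof}
(1) Theorem \ref{thm:Neel} provides ground states $\omega_\pm$ with $\omega_\pm(S_0^3)=\pm n$ and $n\geq\sqrt{a_*}$. Since $\omega_\pm(\Pi_\Lambda)=1$, the norm is at least $\max_\pm|\pm n-\lambda|\geq n$.

(2) Let $\Psi$ be the normalized ground state and $O^3$ the third component of $\mathbf O$. Rotation invariance gives $O^3\Psi\perp\Psi$ and $\|O^3\Psi\|^2=\frac13\langle|\mathbf O|^2\rangle_L$. Since $P_{xy}\Psi=0$,
\[
\langle O^3\Psi,H_{\T_L}O^3\Psi\rangle=\sum_{\{x,y\}}\|[P_{xy},O^3]\Psi\|^2\leq16S^2d\,L^d.
\]
The claim follows from Theorem \ref{thm:torus} and the variational principle.
\end{proof}

\section{Examples: the cubic lattice and large spin}\label{sec:ex}
We evaluate the bounds of Theorem \ref{thm:Neel} at the two ends of their range.

\subsection{The spin-$3$ model on the cubic lattice}
Take $d=3$ and $M=1$, so that $P_{xy}$ projects onto total spin $6$. Then $a_*=4(4-2W_3)>3.86$ and $48/(3+2W_3)<7.96$. Every ergodic periodic ground state therefore satisfies
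\[
1.96<|\bn|<2.83,\qquad0.96\,\chi(k)\leq\mathcal S(k)\leq4\,\chi(k).
\]
The staggered magnetization is more than $65\%$ of its classical value $3$, and the structure factor diverges like $|k|^{-2}$ at the ordering wave vector.

\subsection{Large spin or high dimension}
The lower bound on $|\bn|^2$ equals $(S+1-W_d)^2-W_d^2$. The upper bound exceeds it by
\[
\frac{S+1}{S+2W_d}\,2W_d(2W_d-1).
\]
Since $1\leq W_d\leq W_3$, we conclude that
\begin{equation}
|\bn|=S-(W_d-1)+O(1/S),
\end{equation}
uniformly in $d\geq3$, in $M\geq1$, and in the ergodic periodic ground state. The infrared bound thus gives the exact leading quantum correction to the classical N\'eel state.

\end{document}
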